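\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\Sym{\mathbb S}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\tr{{\rm tr}\,}
\def\cqfd{\hfill$\Box$}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Unbounded scalar minimizers for uniformly convex functionals of the Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scalar minimizers of $\int F(D^ku)\,dx$, where $F$ is smooth, uniformly convex and has bounded second derivatives. For $k=1$ they are smooth by the theorem of De Giorgi and Nash. We show that for $k=2$ they need not even be continuous: in dimension $n\geq 26$ a minimizer may be bounded and discontinuous, or unbounded, and in dimension $n\geq 14$ it may have an unbounded gradient. The minimizers are explicit. They are prescribed first, and the integrand is then deduced from a pointwise inequality on their derivatives. The same criterion gives, for any order $k\geq 2$ and any real number $\kappa<k$, a nonzero scalar minimizer which is homogeneous of degree $\kappa$, provided that the dimension is large enough.
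\end{abstract}

\section{Introduction}
Hilbert's nineteenth problem concerns the regularity of the minimizers of regular variational integrals. Let $B$ be the unit ball of $\RR^n$, and consider the functional
\begin{equation}\label{fun}
\int_B F(D^ku)\,dx,
\end{equation}
whose integrand satisfies, for some constant $C\geq 1$,
\begin{equation}\label{adm}
F\in C^\infty,\qquad C^{-1}\,|Z|^2\leq D^2F(M)[Z,Z]\leq C\,|Z|^2\quad\mbox{for all }M,Z.
\end{equation}
For $k=1$ the answer depends on the number of components of $u$. Scalar minimizers are smooth, by De Giorgi \cite{DG1} and Nash \cite{Nas}. For vector-valued maps, after De Giorgi's linear example \cite{DG2}, Ne\v cas \cite{Nec} found a Lipschitz minimizer which is not $C^1$. \v Sver\'ak and Yan \cite{SY1,SY2} then used null Lagrangians to obtain non-Lipschitz minimizers for $n\geq 3$ and unbounded ones for $n\geq 5$. See \cite{MoSa} for singular examples with few components.

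The scalar problem of order $k\geq 2$ lies between these two cases. Maz'ya \cite{Maz} showed that scalar elliptic equations of higher order may have irregular solutions, and even unbounded ones. However, the coefficients in his examples depend on $x$ or on lower order derivatives of $u$, which \eqref{fun} does not allow. The vectorial examples do not apply either, since they are not gradients. For \eqref{fun} with $k=2$, partial regularity is studied in \cite{BS1}, and a singular minimizer has recently been constructed by Bhattacharya and Skorobogatova \cite{BS2}. Their singularity occurs in dimension five, where all the minimizers are continuous. To our knowledge, it has remained open whether a scalar minimizer of a functional of the Hessian satisfying \eqref{adm} must be locally Lipschitz, continuous, or at least locally bounded.

In this paper we answer these three questions in the negative. We treat the integrand as the unknown: a singular function $u$ is prescribed, and we look for an integrand $F$ for which $u$ is a minimizer.

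Section~\ref{s.cri} gives a sufficient condition for the existence of such an integrand (see Theorem~\ref{thm.cri}). We take from \cite{SY1,SY2} the idea of making $F$ tangent to a quadratic null Lagrangian along the range of $D^ku$. That method requires an inequality for all the pairs of points of the range. In \cite{SY1,SY2} it is checked with the help of the equivariance under all rotations, which is impossible for scalar functions when $k=2$. We use instead null Lagrangians with only $n$ dominant positive directions. The range of $D^ku$ is then a Lipschitz graph over $\RR^n$, and the inequality for pairs follows from a pointwise one.

Section~\ref{s.hes} contains the main result (see Theorem~\ref{thm.main}). Let $P_{14}$ and $P_{26}$ be Cartan's isoparametric cubics in $\RR^{14}$ and $\RR^{26}$. For any small $\ep\geq 0$, the functions
\[
{P_{14}(x)\over|x|^{2+\ep}}\qquad\mbox{and}\qquad{P_{26}(x)\over|x|^{3+\ep}}
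\]
minimize functionals \eqref{fun}, \eqref{adm} with $k=2$. For $\ep>0$ the first one is not Lipschitz and the second one is not bounded. For $\ep=0$ the second one is bounded and discontinuous. Quotients of a cubic form by a power of $|x|$ come from the theory of fully nonlinear equations of second order. They were used there by Nadirashvili and Vl\u adu\c t \cite{NV}, and with Cartan's cubic in $\RR^5$ by Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV}; see also \cite{Chu}. In that theory the solutions are always of class $C^1$.

Section~\ref{s.com} deals with the other orders and with the limits of the construction. For any $k\geq 2$ we obtain in large dimension scalar minimizers which blow up like an arbitrary negative power of $|x|$ (see Theorem~\ref{thm.k}). So, $k=1$ is the only order for which scalar minimizers are locally bounded in every dimension. We do not determine the smallest dimensions in which these singularities occur (see Section~\ref{ss.dim}).

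\subsection*{Notations}
\begin{itemize}
\item $B$ is the open unit ball of $\RR^n$, $S$ is the unit sphere, and $r:=|x|$.
\item $\Sym_k$ is the space of the symmetric $k$-tensors on $\RR^n$. The Euclidean scalar product of two tensors is denoted $M:N$, and $|M|:=\sqrt{M:M}$.
\item $I$ is the unit matrix, and $\xi\odot\eta:={1\over 2}\,(\xi\otimes\eta+\eta\otimes\xi)$.
\item $\partial_e$ is the derivative in the direction $e\in\RR^n$.
\item For a quadratic form $L$, the associated symmetric bilinear form is denoted $L(\cdot,\cdot)$.
\item Homogeneous always means positively homogeneous.
\end{itemize}

\section{A criterion of realizability for a homogeneous function}\label{s.cri}
\begin{Def}
A function $u\in W^{k,2}(B)$ is {\em realizable at order $k$} if there exists $F:\Sym_k\to\RR$ satisfying \eqref{adm} such that $u$ minimizes \eqref{fun} in $u+W^{k,2}_0(B)$.
\end{Def}
By uniform convexity the minimizer is unique, and it is characterized by
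\begin{equation}\label{EL}
\int_B DF(D^ku):D^k\ph\,dx=0\quad\mbox{for all }\ph\in C^\infty_c(B).
\end{equation}

\begin{Thm}\label{thm.cri}
Let $n\geq 3$. Consider a linear map $Q:\Sym_k\to\RR^n$, a linear map $R$ from $\Sym_k$ to a Euclidean space, and a quadratic form $L$ on $\Sym_k$, such that
\begin{equation}\label{null}
L(\xi^{\otimes k})=0\;\;\mbox{for all }\xi\in\RR^n,\qquad L(M)\geq|QM|^2-|RM|^2\;\;\mbox{for all }M\in\Sym_k.
\end{equation}
Let $u\in C^\infty(\RR^n\setminus\{0\})$ be homogeneous of degree $k-\alpha$, with $0<\alpha<n/2$. Assume that $H:=D^ku$ satisfies
\begin{equation}\label{cri}
|R\,\partial_eH(x)|<|Q\,\partial_eH(x)|\quad\mbox{for all }x,e\in S.
\end{equation}
Then $u$ belongs to $W^{k,2}(B)$ and is realizable at order $k$.
\end{Thm}

\noindent{\bf Proof of Theorem~\ref{thm.cri}.}
There are four steps. The first one describes the range of $H$. The second one builds a convex function tangent to $L$ along this range, and the third one regularizes it. The last one checks equation \eqref{EL}. The second and third steps follow a known extension procedure (compare \cite{Gho,MoSa,SY2}), which we give in full.

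\par\medskip\noindent{\it First step: The range of $H$ is a graph.}\par\noindent
The map $\Phi:=QH$ is homogeneous of degree $-\alpha$, and $D\Phi$ is invertible by \eqref{cri}. Since $D\Phi(x)\,x=-\,\alpha\,\Phi(x)$, the map $\Phi$ does not vanish, and $D\Phi(x)\,e$ is parallel to $\Phi(x)$ only if $e$ is parallel to $x$. Hence $\Phi/|\Phi|:S\to S$ is a local diffeomorphism. It is thus a covering, and it is a diffeomorphism because $S$ is simply connected. By homogeneity $\Phi$ is a diffeomorphism of $\RR^n\setminus\{0\}$.

Set $\Gamma:=H\circ\Phi^{-1}$ and $\Gamma(0):=0$. The map $\Gamma$ is homogeneous of degree one and smooth outside the origin, so it is Lipschitz in $\RR^n$. It satisfies $Q\Gamma(y)=y$. By \eqref{cri} and compactness there is $\tau<1$ such that
\[
|R\,D\Gamma(y)\,z|\leq\tau\,|z|\quad\mbox{for }y\neq 0,\ z\in\RR^n.
\]
So $R\Gamma$ is $\tau$-Lipschitz in $\RR^n$, and \eqref{null} yields
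\begin{equation}\label{pos}
L\big(D\Gamma(y)\,z\big)\geq(1-\tau^2)\,|z|^2,\qquad
L\big(\Gamma(y)-\Gamma(y')\big)\geq(1-\tau^2)\,|y-y'|^2,
\end{equation}
the first inequality for $y\neq 0$ and the second one for all $y,y'$. We denote by $K$ the closed cone $\Gamma(\RR^n)$, that is, the range of $H$ together with the origin.

\par\medskip\noindent{\it Second step: A convex function tangent to $L$ along $K$.}\par\noindent
For $\Lambda>0$, define
\[
G(M):=L(M)+\Lambda\,|M-\Gamma(QM)|^2.
\]
This function is homogeneous of degree two and smooth in $\{QM\neq 0\}$. At $N=\Gamma(y)\neq 0$ we have $G(N)=L(N)$, $DG(N)=DL(N)$ and
\[
D^2G(N)[Z,Z]=2\,L(Z)+2\Lambda\,|Z-D\Gamma(y)\,QZ|^2.
\]
If $Z\neq 0$ and the last term vanishes, then $QZ\neq 0$, and $L(Z)>0$ by \eqref{pos}. By compactness we can thus fix $\Lambda$ so that $D^2G$ is positive definite on $K\setminus\{0\}$.

For $\sigma>0$, consider the closed cone
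\[
K_\sigma:=\big\{M\in\Sym_k:\ |M-\Gamma(QM)|\leq\sigma\,|QM|\big\}.
\]
We have $QM\neq 0$ in $K_\sigma\setminus\{0\}$. Hence, setting $DG(0):=0$, the map $DG$ is continuous in $K_\sigma$. We claim that for some $\sigma,\delta>0$,
\begin{equation}\label{two}
G(M)\geq G(N)+DG(N):(M-N)+\delta\,|M-N|^2\quad\mbox{for all }M,N\in K_\sigma.
\end{equation}
Otherwise, there are pairs $(M_j,N_j)$ violating \eqref{two} with $\sigma=\delta=1/j$. By homogeneity we may assume that $\max(|M_j|,|N_j|)=1$, and that these pairs converge to some $(M,N)\in K\times K$. If $M\neq N$, we get $L(M-N)\leq 0$ in the limit, which contradicts \eqref{pos}. If $M=N$, then $N\neq 0$, and Taylor's formula near $N$ contradicts the positivity of $D^2G(N)$. This proves the claim.

Now define, for $M\in\Sym_k$,
\[
F_1(M):=\sup_{N\in K_\sigma}\Big\{G(N)+DG(N):(M-N)+{\delta\over 2}\,|M-N|^2\Big\}.
\]
By \eqref{two} with $M=0$, the expression in braces is at most
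\[
-\,{\delta\over 2}\,|N|^2+C\,|N|\,|M|+{\delta\over 2}\,|M|^2,
\]
so $F_1$ is finite. It is homogeneous of degree two, and $F_1=G$ in $K_\sigma$ by \eqref{two}. Moreover, $F_1-{\delta\over 2}|\cdot|^2$ is convex as a supremum of affine functions.

\par\medskip\noindent{\it Third step: Regularization.}\par\noindent
Let $\rho_j$ be smooth probability densities on the rotation group of the Euclidean space $\Sym_k$, whose supports shrink to the identity. Set
\[
F_{1,j}(M):=\int F_1(OM)\,\rho_j(O)\,dO.
\]
This function is homogeneous of degree two. It is smooth outside the origin, because the group acts transitively on the spheres of $\Sym_k$, and it satisfies $D^2F_{1,j}\geq\delta$ there.

Let $\chi$ be homogeneous of degree zero and smooth outside the origin, with $\chi=1$ in $K_{\sigma/3}$ and $\chi=0$ outside $K_{\sigma/2}$. Since $F_1$ is smooth in the interior of $K_\sigma$, the functions $F_{1,j}$ converge to $F_1$ in $C^2$ near the compact set $K_{\sigma/2}\cap\{|M|=1\}$. Hence, for large $j$ the function
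\[
F_2:=F_{1,j}+\chi\,(F_1-F_{1,j})
\]
satisfies $\delta/2\leq D^2F_2\leq C$ on $\{|M|=1\}$. By homogeneity these bounds hold in $\Sym_k\setminus\{0\}$, and $F_2\in C^{1,1}(\Sym_k)$. We also have $F_2=G$ in $K_{\sigma/3}$.

It remains to regularize at the origin. Let $m:=\min_S|H|$, which is positive since $\Phi$ does not vanish. Let $\zeta$ be smooth, with $\zeta=1$ for $|M|\leq m/4$ and $\zeta=0$ for $|M|\geq m/2$. The usual mollifications $F_{2,j}$ of $F_2$ satisfy the same Hessian bounds as $F_2$, and they converge to $F_2$ in $C^2$ on $\{m/4\leq|M|\leq m/2\}$. Therefore, for large $j$ the function
\[
F:=F_2+\zeta\,(F_{2,j}-F_2)
\]
satisfies \eqref{adm}. As $|H|\geq m$ in $B\setminus\{0\}$, we obtain
\begin{equation}\label{tan}
DF\big(H(x)\big)=DL\big(H(x)\big)\quad\mbox{for }x\in B\setminus\{0\}.
\end{equation}

\par\medskip\noindent{\it Fourth step: The Euler--Lagrange equation.}\par\noindent
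Since $\alpha<n/2$, the pointwise derivatives of $u$ up to order $k$ belong to $L^2(B)$. Those of order less than $k$ are $O(r^{1-\alpha})=o(r^{1-n})$, so integrations by parts produce no term at the origin. Thus $u\in W^{k,2}(B)$. For $\ph\in C_c^\infty(B)$, equality \eqref{tan} gives
\[
\int_B DF(D^ku):D^k\ph\,dx=2\int_B L(D^ku,D^k\ph)\,dx=2\,(-1)^k\int_B u\;p(\partial)\ph\,dx,
\]
where $p(\xi):=L(\xi^{\otimes k})$. By \eqref{null} the polynomial $p$ is zero, that is, $L$ is a null Lagrangian in the sense of \cite{BCO}. This proves \eqref{EL}.
\cqfd

\section{Singular minimizers for functionals of the Hessian}\label{s.hes}
\subsection{The main result}
Cartan \cite{Car} proved that for $n\in\{5,8,14,26\}$ there exists a homogeneous cubic polynomial $P=P_n$ on $\RR^n$ such that
\begin{equation}\label{Car}
|\nabla P(x)|^2=9\,|x|^4,\qquad\Delta P=0.
\end{equation}
It is given by $\sqrt6\,\tr X^3$ on the trace-free Hermitian $3\times 3$ matrices with real, complex, quaternionic or octonionic entries. Only the two identities \eqref{Car} are used below.

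\begin{Thm}\label{thm.main}
There exists $\ep_0>0$ such that for any $\ep\in[0,\ep_0]$, the functions
\[
{P_{14}(x)\over|x|^{2+\ep}}\;\;\mbox{in }\RR^{14}\qquad\mbox{and}\qquad{P_{26}(x)\over|x|^{3+\ep}}\;\;\mbox{in }\RR^{26}
\]
are realizable at order two. Consequently, under condition \eqref{adm} a scalar minimizer of $\int_BF(D^2u)\,dx$
\begin{enumerate}
\item may fail to be locally Lipschitz, for any $n\geq 14$,
\item may be bounded without having a continuous representative, for any $n\geq 26$,
\item may fail to be locally bounded, for any $n\geq 26$.
\end{enumerate}
\end{Thm}

The computations are made in the commutative algebra attached to $P$ (see \cite{Tka} for this point of view). Define the product $\circ$ on $\RR^n$ and the symmetric matrices $A_x$ by
\[
(x\circ y)\cdot z:={1\over 6}\,D^3P[x,y,z],\qquad A_x\,y:=x\circ y.
\]
Then $\nabla P(x)=3\,x\circ x$ and $D^2P(x)=6A_x$, so \eqref{Car} reads as
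\begin{equation}\label{Car2}
|x\circ x|=|x|^2,\qquad\tr A_x=0.
\end{equation}
Define $Q:\Sym_2\to\RR^n$ by $QM\cdot z:=M:A_z$, so that $Q(x\odot y)=x\circ y$. By \eqref{Car2}, condition \eqref{null} holds with
\begin{equation}\label{L}
RM:=M,\qquad L(M):=|QM|^2-|M|^2.
\end{equation}
For $\nu>1$ we set $u:=r^{-\nu}P$, $H:=D^2u$, $\Phi:=QH$, and
\[
\kappa:=3-\nu,\qquad\ell:={n+2\over 2},\qquad a:=6\,(\ell-\nu),\qquad b:=\nu\,(\nu+2).
\]
The proof of Theorem~\ref{thm.main} relies on two lemmas.

\begin{Lem}\label{lem.alg}
For any $x,y\in\RR^n$ we have
\begin{equation}\label{ids}
x\circ(x\circ x)=|x|^2x,\qquad A_{x\circ x}+2A_x^2=|x|^2I+2\,x\otimes x,\qquad A_x:A_y=\ell\,x\cdot y.
\end{equation}
If $x\in S$ and $|P(x)|<1$, then $\Pi:={\rm span}\,(x,x\circ x)$ is a plane which is stable under $\circ$, and $P=r^3\cos3\theta$ on $\Pi$ in suitable polar coordinates. For $z\in\Pi$, the matrix $A_z$ preserves $\Pi^\perp$. Its restriction to $\Pi^\perp$ has trace $0$ and squared norm $(\ell-2)\,|z|^2$.
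\end{Lem}

\begin{Lem}\label{lem.com}
Let $x$, $\Pi$ and $\theta$ be as in Lemma~\ref{lem.alg}, and set $c:=\cos3\theta$, $s:=\sin3\theta$.
\begin{enumerate}
\item[$(i)$] The spaces $\Pi$ and $\Pi^\perp$ are orthogonal for each of the quadratic forms $e\mapsto|\partial_e\Phi(x)|^2$ and $e\mapsto|\partial_eH(x)|^2$.
\item[$(ii)$] On $\Pi^\perp$ both forms are diagonal in an orthonormal basis of eigenvectors of $A_x$. If $e$ is such a vector, its eigenvalue $\lambda$ lies in $[-1,1]$, and
\begin{align*}
|\partial_e\Phi|^2&=(a+2b\,c\lambda)^2,\\
|\partial_eH|^2&=36\,\ell+18\,\nu^2-72\,\nu+(2b^2-12\,\nu b)\,c^2\\
&\quad+\big(72\,\nu^2-24\,(\nu-1)\,b\big)\,c\lambda+72\,\nu^2\lambda^2.
\end{align*}
\item[$(iii)$] Along the unit circle of $\Pi$, with $'$ denoting $d/d\theta$, we have
\begin{align*}
|\Phi|^2&=a^2+(2ab+b^2)\,c^2,\\
|\Phi'|^2&=(a-2b)^2+(10\,ab+5b^2)\,s^2,\\
|H|^2&=\big(\kappa^2(\kappa-1)^2+(\kappa-9)^2\big)\,c^2+18\,(\kappa-1)^2s^2\\
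&\quad+(\ell-2)\,(36+2\,\nu^2c^2),\\
|H'|^2&=\big(9\,(\kappa-1)^2(\kappa-2)^2+(33-9\kappa)^2\big)\,s^2+2\,(\kappa-2)^2(\kappa-9)^2c^2\\
&\quad+(\ell-2)\,(36+18\,\nu^2s^2).
\end{align*}
\end{enumerate}
\end{Lem}

\noindent{\bf Proof of Theorem~\ref{thm.main}.}
We first consider the two sets of parameters
\[
\begin{array}{c|ccccc}
n&\nu&\kappa&\ell&a&b\\ \hline
14&2&1&8&36&8\\
26&3&0&14&66&15
\end{array}
\]
and prove that for some $\delta>0$,
\begin{equation}\label{goal}
L\big(\partial_eH(x)\big)\geq\delta\,|e|^2\quad\mbox{for all }x\in S,\ e\in\RR^n.
\end{equation}
On $S$ the function $P$ is analytic and nonconstant, and $|P|\leq 1$ by \eqref{Car2}. So the points where $|P|<1$ are dense, and it is enough to obtain a uniform bound at these points. By Lemma~\ref{lem.com}~$(i)$ we may treat $\Pi^\perp$ and $\Pi$ separately, which is done in the first two steps. The third step concludes.

\par\medskip\noindent{\it First step: The directions of $\Pi^\perp$.}\par\noindent
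Let $e$ be as in Lemma~\ref{lem.com}~$(ii)$, and set $t:=c\lambda\in[-1,1]$. For $n=26$ we have
\[
|\partial_e\Phi|^2=(66+30\,t)^2\geq 1296,\qquad
|\partial_eH|^2=450-90\,c^2-72\,t+648\,\lambda^2\leq 1170.
\]
For $n=14$, using $\lambda^2\leq 1$ and $c^2\geq t^2$, we have
\begin{align*}
L(\partial_eH)&=(36+16\,t)^2-\big(216-64\,c^2+96\,t+288\,\lambda^2\big)\\
&\geq 792+1056\,t+320\,t^2\geq 56,
\end{align*}
since the last polynomial is increasing in $[-1,1]$.

\par\medskip\noindent{\it Second step: The directions of $\Pi$.}\par\noindent
Let $y:=x'$ be the unit tangent to the unit circle of $\Pi$. For $e=t_1x+t_2y$, the homogeneity of $H$ gives
\[
\partial_eH=(1-\nu)\,t_1H+t_2H'.
\]
So we must check that the Gram matrix of $(H,H')$ for $L$ is positive definite. Lemma~\ref{lem.com}~$(iii)$ and the equality $L(H,H')={1\over 2}L(H)'$ yield
\[
\begin{array}{c|cc}
&n=14&n=26\\ \hline
|\Phi|^2&1296+640\,c^2&4356+2205\,c^2\\
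|H|^2&216+112\,c^2&450+279\,c^2\\
|\Phi'|^2&400+3200\,s^2&1296+11025\,s^2\\
|H'|^2&344+880\,s^2&1080+2421\,s^2\\ \hline
L(H)&1080+528\,c^2&3906+1926\,c^2\\
L(H')&56+2320\,s^2&216+8604\,s^2\\
L(H,H')&-\,1584\,cs&-\,5778\,cs
\end{array}
\]
Let $\gamma:=1584$ for $n=14$, and $\gamma:=5778$ for $n=26$. In both cases we have
\[
L(H)>\gamma\,c^2,\qquad L(H')>\gamma\,s^2,\qquad L(H,H')=-\,\gamma\,cs.
\]
Hence the Gram matrix is positive definite for every $\theta$. It depends only on $\theta$, so its smallest eigenvalue has a positive lower bound independent of $x$. This completes the proof of \eqref{goal}.

\par\medskip\noindent{\it Third step: Conclusion.}\par\noindent
By compactness, $L(\partial_eH(x))$ remains positive for all $x,e\in S$ when $\nu$ is replaced by $\nu+\ep$ with $\ep$ small. In view of \eqref{L} this is condition \eqref{cri}. Moreover, $\alpha=\nu+\ep-1$ lies in $(0,n/2)$. Theorem~\ref{thm.cri} thus shows that the two functions of the statement are realizable. They are nonconstant on $S$, and homogeneous of degrees $1-\ep$ and $-\,\ep$. This proves the three assertions in dimensions $14$ and $26$.

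Finally, let $u$ be realized by $F$ in dimension $n_0$, and let $n>n_0$. Denote by $M_0$ the upper left $n_0\times n_0$ block of a symmetric $n\times n$ matrix $M$, and set
\[
\tilde F(M):=F(M_0)+|M|^2-|M_0|^2,\qquad\tilde u(x):=u(x_1,\dots,x_{n_0}).
\]
Then $\tilde F$ satisfies \eqref{adm}, and the only nonzero block of $D\tilde F(D^2\tilde u)$ is $DF(D^2u)$. By Fubini's theorem $\tilde u$ satisfies \eqref{EL} in the unit ball of $\RR^n$.
\cqfd

\begin{Rem}
Condition \eqref{cri} is open. So any smooth homogeneous function whose degree is close to $0$, and whose restriction to $S$ is close to $P_{26}$ in $C^3(S)$, is also realizable. The symmetry of $P_{26}$ only serves to make the computations explicit.
\end{Rem}

\subsection{Proofs of the technical lemmas}
\noindent{\bf Proof of Lemma~\ref{lem.alg}.}
The first identity of \eqref{ids} is the gradient of $|x\circ x|^2=|x|^4$, and the second one is the derivative of the first. Taking the trace in the second identity we get $2\,|A_x|^2=(n+2)\,|x|^2$. The third identity follows by polarization.

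Let $x\in S$ with $|P(x)|<1$, and set $w:=x\circ x$. We have $|w|=1$ and $x\cdot w=P(x)$, so $\Pi$ is a plane. By \eqref{ids},
\[
x\circ x=w,\qquad x\circ w=x,\qquad w\circ w=2P(x)\,x-w.
\]
Hence $\Pi$ is stable under $\circ$, and the restrictions of $A_x$ and $A_w$ to $\Pi$ are trace-free. So the restriction of $P$ to $\Pi$ is a harmonic binary cubic, whose gradient $3\,z\circ z$ has norm $3\,|z|^2$. It is therefore equal to $r^3\cos3\theta$ for a suitable origin of the angle.

For $z\in\Pi$, the symmetric matrix $A_z$ preserves $\Pi$ and thus $\Pi^\perp$. Its eigenvalues on $\Pi$ are $\pm|z|$. The last assertion follows from $\tr A_z=0$ and $|A_z|^2=\ell\,|z|^2$.
\cqfd

\par\bigskip\noindent{\bf Proof of Lemma~\ref{lem.com}.}
With $w:=x\circ x$, we have in $\RR^n\setminus\{0\}$
\begin{equation}\label{H}
H=6\,r^{-\nu}A_x-\nu\,r^{-\nu-2}\,(6\,w\odot x+P\,I)+b\,r^{-\nu-4}P\,x\otimes x.
\end{equation}
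By \eqref{Car2} and \eqref{ids}, $QI=0$, $QA_x=\ell\,x$ and $Q(w\odot x)=r^2x$. It follows that
\begin{equation}\label{Phi}
\Phi=a\,r^{-\nu}x+b\,r^{-\nu-4}P\,w.
\end{equation}
At the point $x\in S$ and for $e\in\Pi^\perp$, we have $\partial_er=0$, $\partial_eP=0$ and $\partial_ew=2A_xe$. Hence
\begin{equation}\label{de}
\partial_e\Phi=a\,e+2bc\,A_xe,\qquad
\partial_eH=6A_e+2\,v\odot x-6\nu\,e\odot w,
\end{equation}
where $v:=bc\,e-6\nu A_xe$ belongs to $\Pi^\perp$.

\par\medskip\noindent{\it Proof of $(i)$.}
Let $f\in\Pi$ and $e\in\Pi^\perp$. By \eqref{Phi} we have $\partial_f\Phi\in\Pi$, while $\partial_e\Phi\in\Pi^\perp$. By \eqref{H}, $\partial_fH$ is a linear combination of $I$, of matrices $A_z$ and of matrices $z\odot z'$, with $z,z'\in\Pi$. Each of them is orthogonal to each of the three terms of $\partial_eH$ in \eqref{de}. This follows from $\tr A_e=0$, from $A_e:A_z=\ell\,e\cdot z=0$, and from the stability of $\Pi$ under $\circ$.

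\par\medskip\noindent{\it Proof of $(ii)$.}
Since $x\cdot w=c$, formula \eqref{de} gives
\[
|\partial_eH|^2=(36\,\ell+18\,\nu^2)\,|e|^2+2\,|v|^2-12\,\nu c\,v\cdot e+24\,A_xe\cdot v-72\,\nu\,A_we\cdot e.
\]
By \eqref{ids} we have $A_w=I-2A_x^2$ on $\Pi^\perp$. So both quadratic forms are represented on $\Pi^\perp$ by polynomials in $A_x$. For a unit eigenvector $e$ we have $|\lambda|=|x\cdot(e\circ e)|\leq 1$. Substituting $v=(bc-6\nu\lambda)\,e$ and $A_we=(1-2\lambda^2)\,e$, we get the stated formulas.

\par\medskip\noindent{\it Proof of $(iii)$.}
Let $x$ describe the unit circle of $\Pi$, and let $y:=x'$. Then $y'=-\,x$ and $w={1\over 3}\nabla P=c\,x-s\,y$. From \eqref{Phi} we deduce that
\[
\Phi=(a+bc^2)\,x-bcs\,y,\qquad\Phi'=-\,5bcs\,x+(a-2b+5bs^2)\,y,
\]
which gives the first two formulas.

By \eqref{H} the matrix $H$ preserves $\Pi$ and $\Pi^\perp$. On $\Pi^\perp$ we have
\[
H=6A_x-\nu c\,I,\qquad H'=6A_y+3\nu s\,I.
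\]
Since $\dim\Pi^\perp=2\,(\ell-2)$, Lemma~\ref{lem.alg} shows that the squared norms of these blocks are $(\ell-2)(36+2\nu^2c^2)$ and $(\ell-2)(36+18\nu^2s^2)$. On $\Pi$ the matrix $H$ is the Hessian of $r^\kappa\cos3\theta$, namely
\[
\kappa(\kappa-1)\,c\;x\otimes x-6\,(\kappa-1)\,s\;x\odot y+(\kappa-9)\,c\;y\otimes y.
\]
Its derivative with respect to $\theta$ is
\[
-\,3\,(\kappa-1)(\kappa-2)\,s\;x\otimes x+2\,(\kappa-2)(\kappa-9)\,c\;x\odot y+(33-9\kappa)\,s\;y\otimes y.
\]
Adding the squared norms of the blocks, with $|x\odot y|^2=1/2$, we obtain the last two formulas.
\cqfd

\section{Higher orders and limitations}\label{s.com}
\subsection{Singularities of any strength at any order}
Cartan's cubics exist in four dimensions only. To reach any degree of homogeneity and any order, we replace them by the trace of a product of large matrices.

\begin{Thm}\label{thm.k}
Let $k\geq 2$ be an integer and let $\kappa<k$ be a real number. For $d\geq 1$, identify $\RR^n$, $n=(k+1)\,d^2$, with the space of the families $x=(X_0,\dots,X_k)$ of real $d\times d$ matrices. If $d$ is large enough depending on $k$ and $\kappa$, then the function
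\[
u(x):=|x|^{\kappa-k-1}\,\tr(X_0X_1\cdots X_k),
\]
which is homogeneous of degree $\kappa$, is realizable at order $k$.
\end{Thm}

\noindent{\bf Proof of Theorem~\ref{thm.k}.}
Set $P(x):=\tr(X_0\cdots X_k)$ and $\nu:=k+1-\kappa>1$. For $J\subset\{0,\dots,k\}$, denote by $\partial_J$ the tensor of the mixed derivatives with exactly one derivative in each matrix $X_j$, $j\in J$. Let $J_i:=\{0,\dots,k\}\setminus\{i\}$. For $M\in\Sym_k$, let $M_i$ be the block of $M$ having one argument in each factor of index $j\in J_i$. Thus
\[
(D^ku)_i=\partial_{J_i}u,\qquad(\xi^{\otimes k})_i=\bigotimes_{j\in J_i}\xi_j.
\]
We apply Theorem~\ref{thm.cri} with $RM:=(M_0,\dots,M_k)$ and $QM:=(Q_0M,\dots,Q_kM)$, where
\[
Q_iM:V:=M_i:\big(\partial_{J_i}P\big)\big|_{X_i=V}\quad\mbox{for }V\in\RR^{d\times d}.
\]

\par\medskip\noindent{\it First step: The null Lagrangian.}\par\noindent
We have $Q_0(\xi^{\otimes k})=(\xi_1\cdots\xi_k)^T$, so that
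\[
|Q_0(\xi^{\otimes k})|^2=\tr\big(\xi_1\cdots\xi_k\,\xi_k^T\cdots\xi_1^T\big).
\]
Expand this trace as a sum over $2k$ indices. Each index is shared by one factor in odd position and one factor in even position. The matrix $\xi_j$ occupies the positions $j$ and $2k+1-j$, which have different parities. Hence the product of the odd factors is an entry of $T:=\xi_1\otimes\cdots\otimes\xi_k$, and it runs exactly once through the entries of $T$ as the indices vary. The same holds for the product of the even factors.

The trace is therefore equal to $T:\pi_0T$, where $\pi_0$ is a permutation of the entries which does not depend on $\xi$. By cyclic symmetry we obtain permutations $\pi_i$ for all $i$. As they are isometries, the form
\[
L(M):=|QM|^2-\sum_{i=0}^kM_i:\pi_iM_i
\]
satisfies \eqref{null}.

\par\medskip\noindent{\it Second step: The derivatives of $P$.}\par\noindent
Let $J=\{j_1<\cdots<j_q\}$ with $1\leq q\leq k$. The tensor $\partial_JP$ is the multilinear form
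\[
(V_1,\dots,V_q)\mapsto\tr(V_1C_1V_2C_2\cdots V_qC_q).
\]
Here $C_l$ is the product of the matrices $X_j$ lying cyclically between $j_l$ and the next element of $J$, and it is the $d\times d$ unit matrix if there is none. Up to a permutation of the entries we have $\partial_JP=C_1\otimes\cdots\otimes C_q$. At most $q-1$ of the products $C_l$ are empty, and the unit matrix has norm $\sqrt d$. Hence
\begin{equation}\label{dP}
|\partial_JP|\leq d^{(q-1)/2}\prod_{j\notin J}|X_j|.
\end{equation}
We also have $|P|\leq\prod_j|X_j|$. For $J=J_i$ exactly $k-1$ products are empty and the other one is $X_i$, so that
\begin{equation}\label{top}
\partial_{J_i}P:\big(\partial_{J_i}P\big)\big|_{X_i=V}=d^{k-1}\,X_i:V.
\end{equation}

\par\medskip\noindent{\it Third step: Proof of condition \eqref{cri}.}\par\noindent
Write $u=P\,\psi(|x|^2/2)$ with $\psi(t):=(2t)^{-\nu/2}$. The Leibniz formula gives
\begin{equation}\label{Lei}
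H_i=\sum_{J\subset J_i}\psi^{(k-|J|)}\;\partial_JP\otimes\bigotimes_{j\in J_i\setminus J}X_j,
\end{equation}
each factor being put in its own place. Since $P$ is multilinear, we deduce that
\begin{equation}\label{QH}
Q_iH:V=\sum_{J\subset J_i}\psi^{(k-|J|)}\;\partial_JP:\big(\partial_JP\big)\big|_{X_i=V}.
\end{equation}
In the sequel $C$ denotes constants depending only on $k$ and $\nu$. Let $x,e\in S$. By \eqref{dP} and multilinearity, $\partial_JP$ and $\partial_e\partial_JP$ have norms at most $C\,d^{(|J|-1)/2}$ if $J\neq\emptyset$, and at most $C$ if $J=\emptyset$. The same bounds hold when $X_i$ is replaced by a fixed matrix $V$ with $|V|=1$. So \eqref{Lei} implies that
\[
|R\,\partial_eH(x)|\leq C\,d^{(k-1)/2}.
\]
By \eqref{top}, the terms $J=J_i$ in \eqref{QH} contribute $d^{k-1}r^{-\nu}x$ to $QH$. The derivative in the direction $e$ of the sum of the other terms has norm at most $C\,d^{k-2}$. The differential of $r^{-\nu}x$ at $x\in S$ is $I-\nu\,x\otimes x$, whose eigenvalues are $1$ and $1-\nu$. Therefore
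\[
|Q\,\partial_eH(x)|\geq\min(1,\nu-1)\,d^{k-1}-C\,d^{k-2}.
\]
Since $k\geq 2$, condition \eqref{cri} holds for large $d$. We then also have $0<\alpha=\nu-1<n/2$, and Theorem~\ref{thm.cri} applies.
\cqfd

\begin{Rem}
The last step compares $d^{k-1}$ with $d^{(k-1)/2}$. There is no gain for $k=1$, in accordance with the theorem of De Giorgi and Nash.
\end{Rem}

\subsection{The case of a radial function}
The scalar analogues of the equivariant maps of \cite{Nec,SY2} are the radial functions. They provide no example at order two.
\begin{Pro}
A radial function which is realizable at order two is a quadratic polynomial.
\end{Pro}
\begin{proof}
A radial function $u\in W^{2,2}(B)$ is of class $C^1$ in $\bar B\setminus\{0\}$. Choose $q(x):=c_0+c_1|x|^2$ with the same value and the same radial derivative as $u$ on $S$. Then $q\in u+W^{2,2}_0(B)$. Since $DF(D^2q)$ is constant, $q$ satisfies \eqref{EL}. The uniqueness of the minimizer gives $u=q$.
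\end{proof}

\subsection{The remaining dimensions}\label{ss.dim}
For $k=2$, the method of difference quotients and Gehring's lemma show that any minimizer belongs to $W^{3,q}_{\rm loc}(B)$ for some $q>2$ (see \cite{Gia} for the method, and \cite{BS1}). So the minimizers are of class $C^1$ for $n\leq 4$, and continuous for $n\leq 6$. We do not claim that the dimensions $14$ and $26$ of Theorem~\ref{thm.main} are optimal. Our results do not decide whether there are non-Lipschitz minimizers for $5\leq n\leq 13$, or unbounded ones for $7\leq n\leq 25$.

\begin{thebibliography}{99}
\bibitem{BCO}{\sc J.M.~Ball, J.C.~Currie \& P.J.~Olver}: ``Null Lagrangians, weak continuity, and variational problems of arbitrary order'', {\em J. Funct. Anal.}, {\bf 41} (1981), 135--174.

\bibitem{BS1}{\sc A.~Bhattacharya \& A.~Skorobogatova}: ``Variational integrals on Hessian spaces: partial regularity for critical points'', arXiv:2307.01191.

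\bibitem{BS2}{\sc A.~Bhattacharya \& A.~Skorobogatova}: ``A singular minimizer of a uniformly convex Hessian-dependent functional'', arXiv:2611.20396.

\bibitem{Car}{\sc \'E.~Cartan}: ``Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques'', {\em Math. Z.}, {\bf 45} (1939), 335--367.

\bibitem{Chu}{\sc B.~Chu}: ``Nirenberg's theorem and singular solutions from traceless symmetric matrices'', arXiv:2609.25416.

\bibitem{DG1}{\sc E.~De Giorgi}: ``Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari'', {\em Mem. Accad. Sci. Torino (3)}, {\bf 3} (1957), 25--43.

\bibitem{DG2}{\sc E.~De Giorgi}: ``Un esempio di estremali discontinue per un problema variazionale di tipo ellittico'', {\em Boll. Un. Mat. Ital. (4)}, {\bf 1} (1968), 135--137.

\bibitem{Gho}{\sc M.~Ghomi}: ``Strictly convex submanifolds and hypersurfaces of positive curvature'', {\em J. Differential Geom.}, {\bf 57} (2001), 239--271.

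\bibitem{Gia}{\sc M.~Giaquinta}: {\em Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Annals of Mathematics Studies {\bf 105}, Princeton University Press, 1983.

\bibitem{Maz}{\sc V.G.~Maz'ya}: ``Examples of nonregular solutions of quasilinear elliptic equations with analytic coefficients'', {\em Funct. Anal. Appl.}, {\bf 2} (1968), 230--234.

\bibitem{MoSa}{\sc C.~Mooney \& O.~Savin}: ``Some singular minimizers in low dimensions in the calculus of variations'', {\em Arch. Ration. Mech. Anal.}, {\bf 221} (2016), 1--22.

\bibitem{NTV}{\sc N.~Nadirashvili, V.~Tkachev \& S.~Vl\u adu\c t}: ``A non-classical solution to a Hessian equation from Cartan isoparametric cubic'', {\em Adv. Math.}, {\bf 231} (2012), 1589--1597.

\bibitem{NV}{\sc N.~Nadirashvili \& S.~Vl\u adu\c t}: ``Singular viscosity solutions to fully nonlinear elliptic equations'', {\em J. Math. Pures Appl.}, {\bf 89} (2008), 107--113.

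\bibitem{Nas}{\sc J.~Nash}: ``Continuity of solutions of parabolic and elliptic equations'', {\em Amer. J. Math.}, {\bf 80} (1958), 931--954.

\bibitem{Nec}{\sc J.~Ne\v cas}: ``Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity'', in {\em Theory of Nonlinear Operators}, Akademie-Verlag, Berlin, 1977, 197--206.

\bibitem{SY1}{\sc V.~\v Sver\'ak \& X.~Yan}: ``A singular minimizer of a smooth strongly convex functional in three dimensions'', {\em Calc. Var. Partial Differential Equations}, {\bf 10} (2000), 213--221.

\bibitem{SY2}{\sc V.~\v Sver\'ak \& X.~Yan}: ``Non-Lipschitz minimizers of smooth uniformly convex functionals'', {\em Proc. Natl. Acad. Sci. USA}, {\bf 99} (2002), 15269--15276.

\bibitem{Tka}{\sc V.G.~Tkachev}: ``A Jordan algebra approach to the cubic eiconal equation'', {\em J. Algebra}, {\bf 419} (2014), 34--51.
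\end{thebibliography}
\end{document}
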